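# Two derivatives of the Lyapunov exponent in the Sinai billiard

Claude

*Autonomous unpublished manuscript*

**Abstract -** We study the Lyapunov exponent $\lambda$ of planar dispersing billiards as a function of the table. In every smooth family of tables, with finite or infinite horizon, $\lambda$ has a locally Lipschitz first derivative. For the Sinai billiard with disk radius $R$, the law $\lambda=-2\log R+C_*+o(1)$, found by Dahlqvist and proved by Boca and Zaharescu, can be differentiated twice: $\lambda'=-2/R+O(R^{-1/2-\varepsilon})$ and, almost everywhere, $\lambda''=2/R^2+O(R^{-3/2-\varepsilon})$. The second derivative is governed by the roots of $j^2+1\equiv0 \pmod N$. It fails to exist at infinitely many of the radii where corridors open, so the regularity obtained is optimal.

# 1 Theory

## 1.1 An exact expansion

Let a point particle move among disjoint convex scatterers in the plane. The array is periodic under $P\mathbb Z^2$, $P\ge1$, has $M$ scatterers per cell, and depends on a parameter $t$ in a compact interval. Each scatterer $K$ has a centre $z_K$, chosen periodically and independently of $t$. Its boundary point with outer normal angle $\phi$ is $z_K+\gamma_K(\phi,t)$, with $\gamma_K$ smooth.

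Fix $C_0$ such that $\|\gamma_K\|_{C^4}\le C_0$, the radius of curvature $r$ and the smallest gap $\tau_*$ are at least $1/C_0$, and $K$ contains the disk of radius $1/C_0$ about $z_K$. Every smooth family of dispersing tables on the square torus has this form on short parameter intervals. Constants written $C$ depend only on $C_0$ and $M$, while $C_P$ may also depend on $P$. We write $d(K,\tilde K)=|z_K-z_{\tilde K}|$. A segment joining $K$ to $\tilde K$ has length $d+O(1)$, and this length is comparable to $d$.

An orbit has collision points $q_i$, normal angles $\phi_i$ and scattering angles $\alpha_i$. Flight $i$ runs from $q_i$ to $q_{i+1}$, with length $\tau_i$ and direction $\theta_i$. Put
$$c_i=\cos\alpha_i,\qquad \rho_i=\tfrac12 r_ic_i,\qquad \ell_i=\tau_i+\rho_i+\rho_{i+1}.$$
The invariant measure is $d\nu=2\rho\,d\phi\,d\alpha$, and its mass $|\nu|$ is twice the perimeter per cell. It equals $d\theta\,dp$ in terms of the direction and offset of the line carrying a flight.

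A narrow beam, of width $y_i$ at $q_i$ and angular spread $u_i$ on flight $i$, obeys
$$y_{i+1}=y_i+\tau_iu_i,\qquad u_{i+1}=u_i+y_{i+1}/\rho_{i+1}.\tag{1}$$
Let $D_{ij}$ be the determinant of the symmetric tridiagonal matrix with diagonal $\ell_i,\dots,\ell_{j-1}$ and off-diagonal $-\rho_{i+1},\dots,-\rho_{j-1}$, with $D_{ii}=1$. The beam with $y_0=\rho_0$, $u_0=1$, which is flat just before $q_0$, has $u_n=D_{0n}/(\rho_1\cdots\rho_n)$. Determinants of this kind are a classical way to express stability [4]. Expanding along the last or first row gives, by induction,
$$\tau_j+\rho_{j+1}\le \frac{D_{i,j+1}}{D_{ij}}\le\ell_j,\qquad \tau_i+\rho_i\le\frac{D_{ij}}{D_{i+1,j}}\le\ell_i.\tag{2}$$

The Lyapunov exponent $\lambda$ of the collision map equals its entropy. Sinai's formula [5, 6] states that $|\nu|\lambda=\int\log(y_1/y_0)\,d\nu$, evaluated on the limit as $n\to\infty$ of beams that are flat before $q_{-n}$. Since $\log(u_0/y_0)$ is integrable, we may replace $y_1/y_0$ by $u_1/u_0$. By (2) and dominated convergence,
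$$|\nu|\lambda=-\int\log\rho\,d\nu+\lim_{n\to\infty}\int\log\frac{D_{0n}}{D_{0,n-1}}\,d\nu .$$
The Desnanot–Jacobi identity reads $D_{0n}D_{1,n-1}=(1-X_n)D_{0,n-1}D_{1n}$, where
$$X_n=\frac{(\rho_1\cdots\rho_{n-1})^2}{D_{0,n-1}D_{1n}},\qquad n\ge2 .$$
Invariance of $\nu$ makes the limit telescope:
$$|\nu|\lambda=-\int\log\rho\,d\nu+\Psi+\sum_{n\ge1}E_n,\qquad \Psi=\int\log d\,d\nu,\quad E_n=\int G_n\,d\nu .\tag{3}$$
Here $d$ is the distance between the centres at the ends of flight $0$, $G_1=\log(\ell_0/d)$, and $G_n=\log(1-X_n)$ for $n\ge2$.

The first two terms of (3) correspond to the multiplicative weight of Dahlqvist [1]. The first is smooth in $t$. We shall bound the second derivatives of all the others.

Put $X_1=1/\tau_0$, $\rho_*=\sup r/2$ and $\eta=\rho_*/(\rho_*+\tau_*)\le1-1/C$. For $\tau\ge\tau_*$ we have $1/\tau\le C\eta$ and $\rho_i/(\rho_i+\tau)\le\min(\eta,\,Cc_i\eta,\,C/\tau)$. For $n\ge2$, (2) gives
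$$X_n\le\prod_{i=1}^{n-1}\frac{\rho_i}{\rho_i+\tau_{i-1}}\cdot\frac{\rho_i}{\rho_i+\tau_i}.$$
Hence $|G_n|\le CX_n$ for all $n\geq 1$, and
$$X_n\le Cc_ic_j\eta^n\quad(0<i,j<n),\qquad X_n\le C\eta^{n-1}/\tau_k\quad(0\le k<n).\tag{4}$$

## 1.2 Long flights

A segment is *free* if it does not enter the interior of a scatterer. We call $\tilde K$ *visible* from $K$ if a free segment joins them.

**Lemma 1.**

(a) At most $C\min(1+L,\,1+L^2/P^2)$ scatterers with $d\le L$ are visible from $K$.

(b) A free segment of length $\tau$ leaving $K$ at angle $\alpha$ to the normal has $\cos^2\alpha\le CP^2/\tau$.

(c) Apart from finitely many lattice directions, a tangent line to $K$ enters a scatterer within distance $CP^2$, on at least one side of the point of tangency.

*Proof.* Let $w_\perp$ denote the component of $w$ normal to the given line. By Minkowski's theorem there is a primitive $w\in P\mathbb Z^2$ with $|w_\perp|\le1/C_0$ and $|w|\le CP^2$. The centres of the translates of $K$ lie on rows parallel to $w$, a distance $P^2/|w|$ apart.

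A free segment cannot cross a row at distance more than $|w|$ from its ends, since it would pass within $|w_\perp|/2$ of a centre. Thus $(\tau-2|w|)|w_\perp|\le P^2$, and so $\tau|w_\perp|\le CP^2$.

If the segment joins $K$ to $\tilde K$, then $|\det(w,z_{\tilde K}-z_K)|\le CP^2$. For each $w$ this leaves $C(1+L/|w|)$ possibilities with $d\le L$. Summing over $w$ gives $C(P^2+L)$. Together with the trivial bound $C(1+L^2/P^2)$, this proves (a).

In (b), the line is at distance at least $\cos^2\alpha/C$ from both parallel tangents of $K$. If $|w_\perp|$ is smaller than this, the line cuts both $K+w$ and $K-w$. By convexity it cuts them on opposite sides of $K$, so $\tau\le CP^2$. Otherwise $\cos^2\alpha\le C|w_\perp|\le CP^2/\tau$.

In (c), the line cuts one of $K\pm w$ unless $w_\perp=0$. ∎

Dyadic summation of (a) gives
$$S:=\sup_{K,t}\sum_{\tilde K\text{ visible}}d^{-2}\le C,\qquad \sum_{\tilde K\text{ visible}}d^{-1}\min(1,P^2/d)\le C.\tag{5}$$

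## 1.3 Fans

A *fan* is either the family of rays leaving a fixed boundary point, or the family leaving a scatterer tangentially with a fixed orientation. We parametrize it by the initial direction $\theta$. Throughout Section 1 a prime denotes $d/d\theta$.

A fan is a beam with $y_0=0$ and $u_0=1$, so the formulas above apply with $\rho_0=0$. Write $\sigma$ for the length of its first flight. For $i\ge 1$,
$$|\phi_i'|=\frac{y_i}{2\rho_i},\qquad|\alpha_i'|=\frac{y_i}{2\rho_i}+u_{i-1},\qquad \frac{\sigma}{Cc_i}\le|\alpha_i'|\le u_i ,\tag{6}$$
and (1) gives
$$\frac1{u_m}\le\prod_{j=1}^m\frac{\rho_j}{\rho_j+\tau_{j-1}}\le Cc_i\eta^m\qquad(1\le i\le m).\tag{7}$$

Let $\mathcal I_m$ be the set of maximal open intervals of $\theta$ on which the first $m$ flights are finite and have no tangency after the source. The set $\mathcal I_0$ consists of the whole fan. The *children* of $I\in\mathcal I_m$ are the intervals of $\mathcal I_{m+1}$ inside it.

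Throughout $I$, flight $m$ starts on one scatterer $K$. At most $C$ of these flights are tangent to a given $\tilde K$, for the following reason.

- The directions from one scatterer to another lie in a half circle. Since $\theta_m=\theta_{m-1}+2\alpha_m-\pi$, the monotone function $\theta_m$ varies by at most $3\pi$.
- Suppose $\theta_m$ stays in the half circle belonging to $K,\tilde K$, and consider the signed distance from the line of flight to a parallel tangent of $\tilde K$. At each zero, its derivative is the beam width at a point ahead of $q_m$. This has a fixed sign, so there is at most one zero.

Assign to each child the first scatterer touched tangentially by flight $m$ at one of its ends inside $I$. If the child is all of $I$, assign its target. The assigned scatterer is visible from $K$, is used at most $C$ times, and satisfies $d\le C\tau_m$ on the child. By (5) and Lemma 1(b),
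$$\sum_{\text{children}}\sup\tau_m^{-2}\le CS,\qquad \sum_{\text{children}}\sup\frac{c_m^2}{\tau_m}\le C\quad(m\ge1).\tag{8}$$

The next estimate is related to the growth lemmas of [6], but needs no distortion bounds.

**Lemma 2.** For every fan, $A_m=\sum_{I\in\mathcal I_m}\sup_Iu_m^{-2}$ satisfies
$$A_m\le(CS)^m,\qquad A_m\le C_P(m+1)\eta^m .$$

*Proof.* Put $f_m=u_m^{-2}$. Since $f_{m+1}\le Cf_m\tau_m^{-2}$, the first bound follows from (8).

The spread $u_m$ is a polynomial with positive coefficients, of degree one in each $\tau_{i-1}$ and $1/\rho_i$. By (6), $|\tau_{i-1}'|+|\rho_i'|\le Cu_m$. With (7) this gives
$$|f_m'|\le Cu_m^{-1}\sum_{i=1}^m c_i^{-1}\le Cm\eta^m,\qquad \sum_{I\in\mathcal I_m}\operatorname{Var}_If_m\le Cm\eta^m.$$

Let $m\ge1$ and $I\in\mathcal I_m$. By Lemma 1(b), $\tau_m$ is locally bounded on $I$, so the children are separated by isolated tangent rays. On one side of such a ray, the neighbouring rays hit the first tangent scatterer with $c_{m+1}\to0$. Call this a *grazing end* of the child. There $f_{m+1}\to0$, so a child with a grazing end has $\sup f_{m+1}\le\operatorname{Var}f_{m+1}$.

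Suppose first that no child of $I$ has two grazing ends. Then at most one child has none. Indeed, if two such children had $s$ children between them, the $s+1$ separating rays would put $s+1$ grazing ends on those $s$ children. The exceptional child contributes at most $\eta^2\sup_If_m$.

Suppose next that some child has two grazing ends. On it $\alpha_{m+1}$ sweeps $(-\pi/2,\pi/2)$. Where $|\alpha_{m+1}|\le\pi/4$, Lemma 1(b) gives $\tau_m\le C_P$, and hence $|\alpha_{m+1}'|\le u_{m+1}\le C_Pu_m$. Therefore $\int_Iu_m\,d\theta\ge1/C_P$, and
$$\inf_If_m\le C_P\int_Iu_m^{-1}d\theta\le C_P\eta^m|I| .$$
By (8), the children of $I$ together contribute at most $C\sup_If_m\le C_P(\eta^m|I|+\operatorname{Var}_If_m)$.

Summing over $I$ gives $A_{m+1}\le\eta^2A_m+C_Pm\eta^m$, which proves the second bound. ∎

Define weights $\beta_1=\sigma^{-2}$ and $\beta_m=u_{m-1}^{-2}\tau_{m-1}^{-1}$ for $m\ge2$. Let $B_m$ be the supremum of $\sum_{I\in\mathcal I_m}\sup_I\beta_m$ over all fans and all $t$. For $m\ge2$,
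$$\beta_m\le Cu_{m-2}^{-2}\,\tau_{m-2}^{-2}\,c_{m-1}^2/\tau_{m-1}.$$
So (8) and Lemma 2 give, for all $m\ge1$,
$$B_m\le(CS)^{\max(1,m-1)},\qquad B_m\le C_P\,m\,\eta^m.\tag{9}$$

Now take an orbit of $n$ flights, and a point on flight $k$ that is either $q_k$ or a point of tangency. The rest of the orbit is a ray of a fan, with $m=n-k$ flights. We claim that
$$X_n/\sigma\le C\eta^k\beta_m,\tag{10}$$
where $\sigma$, $\beta_m$ and, below, $u_{m-1}$ refer to that fan.

For $m=1$ this follows from (4). For $m\ge2$ put $\Pi=D_{k+1,n-1}$. By (2),
$$D_{0,n-1}\ge\Pi\prod_{i=0}^k(\tau_i+\rho_i),\qquad D_{1n}\ge\Pi\,\tau_{n-1}\prod_{i=1}^k(\tau_i+\rho_i),\qquad u_{m-1}\le\frac{C\sigma\Pi}{\rho_{k+1}\cdots\rho_{n-1}}.$$
Hence
$$\frac{X_n}\sigma\le C\beta_m\,\frac{\sigma}{\tau_0}\prod_{i=1}^k\frac{\rho_i^2}{(\tau_i+\rho_i)^2},$$
and (10) follows from $\sigma\le\tau_k$.

Combining (10) with (6) and (7) also gives
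$$\frac{X_n|\alpha_i'|}{\sigma c_i}\le\frac{C\eta^k}{c_iu_{m-1}\tau_{n-1}}\le C\eta^n\qquad(k<i<n).\tag{11}$$
Since $X_n$ is symmetric under time reversal, the same statements hold for backward fans.

## 1.4 Orbits with fixed end points

At fixed initial conditions, the sensitivity of an orbit to $t$ grows exponentially. We therefore fix its two ends.

Choose an itinerary $K_0,\dots,K_n$, modulo lattice translations. A *formal orbit* consists of points $q_i\in\partial K_i$ with all $c_i>0$ that obey the reflection law for $0<i<n$. Obstacles met during the flights are ignored.

A formal orbit is determined by $(\phi_0,\phi_n,t)$. Indeed, the total length is a convex function whose gradient in $q_i$ is $-2c_i$ times the outer normal. The orbit is therefore its unique minimizer on $K_1\times\dots\times K_{n-1}$.

The reflection law is $\theta_{i-1}+\theta_i=2\phi_i+\pi$, where $\theta_i=\arg(q_{i+1}-q_i)$. As a function of $(\phi_i,\phi_{i+1},t)$, the angle $\theta_i$ has first and second derivatives $O(1/\tau_i)$, and
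$$\partial\theta_i/\partial\phi_i=-2\rho_i/\tau_i,\qquad\partial\theta_i/\partial\phi_{i+1}=-2\rho_{i+1}/\tau_i.$$
Any first or second derivative $\xi_i$ of $\phi_i$ with respect to $(\phi_0,\phi_n,t)$ thus solves
$$\xi_i+\frac{\rho_{i-1}\xi_{i-1}+\rho_i\xi_i}{\tau_{i-1}}+\frac{\rho_i\xi_i+\rho_{i+1}\xi_{i+1}}{\tau_i}=s_i\qquad(0<i<n).$$
Here $|\xi_0|,|\xi_n|\le1$, and $s_i$ is bounded in terms of derivatives of lower order.

If $\rho_i|\xi_i|$ is largest at an interior index, both fractions have the sign of $\xi_i$ there, so $|\xi_i|\le|s_i|$. This bounds $\max\rho_i|\xi_i|$, and the equation then bounds every $\xi_i$. It also shows that the linear system is invertible.

Consequently formal orbits exist on an open set of $(\phi_0,\phi_n,t)$, and the part where all $c_i\ge\epsilon$ is compact. Uniformly in $n$ and in the itinerary,

$$\text{first and second derivatives of }q_i,\phi_i,\alpha_i,\rho_i,\tau_i\text{ are }O(1),\text{ and those of }\theta_i\text{ are }O(1/\tau_i).\tag{12}$$

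By (6), applied to the fan from $q_0$, the measure in these coordinates is
$$d\nu=J\,d\phi_0\,d\phi_n,\qquad J=4\rho_0\cdots\rho_n/D^\circ,$$
where $D^\circ$ is $D_{0n}$ with $\rho_0=\rho_n=0$.

Each of our determinants belongs to a matrix bounded below by $\tau_*$, in which each $\tau_i$ and $\rho_i$ enters linearly through a rank-one matrix of norm at most $2$. So its logarithm has bounded first and second partial derivatives in these variables.

Take a smooth increasing cutoff $\psi$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Put
$$\Gamma=G_n\prod_{i=0}^n\psi(c_i/\epsilon),\qquad W=\Gamma J,\qquad \delta_i=1+\epsilon^{-1}\mathbf 1_{c_i\le\epsilon}\le2/c_i .$$
A dot denotes $\partial_t$ at fixed $\phi_0,\phi_n$. The product rule and (12) give
$$|\dot W|\le CJX_n\sum_{i=0}^n\frac1{c_i},\qquad |\ddot W|\le CJX_n\Big(\sum_{(i,j)\ne(0,0),(n,n)}\frac1{c_ic_j}+\frac{\delta_0}{c_0}+\frac{\delta_n}{c_n}\Big).\tag{13}$$
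No terms $c_0^{-2}$ or $c_n^{-2}$ occur, because $c_0$ and $c_n$ appear only to the first power in $J$, and $(c\,\psi(c/\epsilon))$ has second derivative $O(\epsilon^{-1}\mathbf 1_{c\le\epsilon})$.

In the situation of (10), $\alpha_n$ is monotone on each interval of $\mathcal I_m$, and $\int\delta_n\,d\alpha_n\le C$. Together with (6) this gives
$$\int X_n\frac{\delta_n}{c_n}\,d\theta\le C\int\frac{X_n}{\sigma}\,\delta_n|\alpha_n'|\,d\theta\le C\eta^kB_{n-k}.\tag{14}$$
All these bounds are independent of $\epsilon$.

## 1.5 Two derivatives

**Proposition 3.** The function $E_n(t)$ has a Lipschitz derivative, with Lipschitz constant at most $Cn^2\Omega_n$, where
$$\Omega_n=\sum_{k=0}^{n-1}\eta^kB_{n-k}+\eta^{n-1}S+\eta^{\max(n,2)}.$$

*Proof.* Let $\chi$ be the indicator that no flight of the formal orbit meets another scatterer, and put $e(t)=\int\chi W\,d\phi_0\,d\phi_n$.

Near each point of the compact support of $W$, $\chi$ is a finite product of indicators of sets $\{g>0\}$. Here $g$ is the signed distance from the line of some flight $k$ to a parallel tangent of some scatterer. By (12), the first and second derivatives of $g$ are $O(1)$.

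At fixed $t$, the curve $g=0$ is a piece of a tangent fan, with parameter $\theta=\theta_k$, and $d\nu=dg\,d\theta$. Along it, any other constraint $\tilde g$ has at its zeros a derivative equal to plus or minus the fan width, which is nonzero. The boundary curves are thus pairwise transversal. So $e$ is Lipschitz and, almost everywhere,
$$\dot e=\int\chi\dot W\,d\phi_0\,d\phi_n+\sum_g\int\chi_g\,\Gamma\dot g\,d\theta,\tag{15}$$
where $\chi_g$ is the indicator of the remaining constraints.

We differentiate (15) once more and sum absolute values over all itineraries. In this sum the double integrals combine into integrals against $\nu$. The single integrals combine into integrals over $2M$ tangent fans for each $k$. There are four contributions.

*(i) The integral of $\chi\ddot W$.* Use (13). By (4) and $\int d\nu/c_j\le C$, the terms with an interior index contribute $Cn^2\eta^n$. They occur only for $n\ge2$.

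The other terms are bounded by $CX_n(\delta_0+\delta_n)/(c_0c_n)$. Write $d\nu/c_0=r_0\,d\phi_0\,d\theta_0$ and apply (14) to the fan from $q_0$. This bounds the part containing $\delta_n$ by $CB_n$. The part containing $\delta_0$ is its time reverse.

*(ii) The boundary terms of the first integral.* Their integrand is $\chi_g\dot g\,\dot W/J$, which is at most $CX_n\sum_ic_i^{-1}$. Interior indices are handled by (4), and the indices $0,n$ by (14). After summing over $k$, the total is at most $Cn^2\Omega_n$.

*(iii) The variation of $\Gamma\dot g$.* On the surface $g=0$ use coordinates $(\theta,t)$, and let $Z$ be the $t$-derivative at fixed $\theta$.

The difference $Z-\partial_t$ is a variation at fixed $t$, so it obeys (1). By (12), its displacement at the tangency is $O(1)$ and its angle is $O(1/\tau_k)$. Its displacement is therefore $O(1)$ along all of flight $k$. On arrival at $q_{k+1}$ it is bounded, componentwise, by $C/\sigma$ times the beam $(y,u)=(\sigma,1)$ of the forward fan. This bound persists, since (1) has positive coefficients. Hence
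$$|Z\phi_i|+|Z\alpha_i|\le C\omega_i,\qquad \omega_i=|\alpha_i'|/\sigma\ge1/C,$$
for $i>k$. The same holds for $i\le k$, with $\sigma$ taken from the backward fan.

We also have $Z=\partial_t+(Z\phi_0)\partial_{\phi_0}+(Z\phi_n)\partial_{\phi_n}$, so $|Z\dot g|\le C(\omega_0+\omega_n)$. Therefore
$$|Z(\Gamma\dot g)|\le CX_n\Big(\sum_{0<i<n}\frac{\omega_i}{c_i}+\delta_0\omega_0+\delta_n\omega_n\Big).$$
By (11) and (14), the total is again at most $Cn^2\Omega_n$.

*(iv) The moving ends of the set $\chi_g=1$.* Locally this set is an interval between a maximum and a minimum of finitely many smooth functions of $t$. So the single integrals in (15) are Lipschitz. For almost every $t$, each end of a nonempty interval contributes at most $CX_n|Z\tilde g/\tilde g'|$, where $\tilde g=0$ is a second tangency at that end.

Suppose $\tilde g$ belongs to a later flight, and let $y\ge\sigma$ be the fan width there. Then $|\tilde g'|=y$, and the argument of (iii) gives $|Z\tilde g|\le C(1+y/\sigma)$. The contribution is at most $CX_n/\sigma$. Such an end is also an end of an interval of $\mathcal I_{n-k}$. Each of these ends is used at most once, because different itineraries occupy disjoint sets of $\theta$. By (10), the total is at most $C\eta^kB_{n-k}$. Earlier flights are treated by time reversal.

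Suppose instead that $\tilde g$ belongs to flight $k$. The two tangent scatterers are then mutually visible, at some distance $d$. We have $|Z\tilde g|\le C$ and $|\tilde g'|\ge d/C$, and (4) gives $X_n\le C\eta^{n-1}/d$. Two scatterers have four common tangents, so the total is at most $C\eta^{n-1}S$.

We have shown that $\sum|\ddot e|\le Cn^2\Omega_n$ almost everywhere. Finite sums of the functions $e$ converge pointwise to $E_n$ as the set of itineraries grows and $\epsilon\to0$. A bound $|\ddot f|\le A$ survives pointwise limits, since it says that $At^2/2\pm f$ are convex. ∎

By (9), $\Omega_n\le C_Pn^2\eta^n$. So $\sum_nE_n$ has a Lipschitz derivative.

## 1.6 The leading term

It remains to treat $\Psi$. Let $h_K(\phi,t)$ be the support function of $K$. The tangent line with normal angle $\phi$ first meets scatterers $K_-$ and $K_+$ in its two directions. When this line moves outward, flights $K_-\to K_+$ are replaced by pairs $K_-\to K\to K_+$. Counting both directions of travel,
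$$\dot\Psi=2\sum_K\int_0^{2\pi}\dot h_KF_K\,d\phi,\qquad F_K=\log\frac{d(K_-,K)\,d(K,K_+)}{d(K_-,K_+)},\tag{16}$$
where the sum runs over one cell.

To justify (16), fix a direction that is not a lattice direction. Its flights have bounded length, uniformly in $t$. The integral over the offset $p$ is then a piecewise linear function of finitely many values of support functions. Its derivative is the integrand of (16) whenever the direction is not that of a common tangent, and for each $t$ this excludes only countably many directions. By Lemma 1(c), the shorter of the distances to $K_\pm$ is at most $C_P$, so $|F_K|\le C_P$. Fubini's theorem now gives (16) for almost every $t$, with $\Psi$ absolutely continuous.

Next we show that the right side of (16) is Lipschitz. The normal angle of a common tangent to $K$ and $\tilde K$ is smooth in $t$ and moves with speed at most $C/d(K,\tilde K)$. By Sard's theorem, for almost every $\phi$ the function $t\mapsto F_K$ has finitely many jumps. They occur when the line becomes a free common tangent with some $\tilde K$, which we take to be the nearest one.

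Such a jump is at most $C_P/d(K,\tilde K)$. This is clear when $d$ is bounded. If $\tilde K$ lies far ahead, Lemma 1(c) shows that $K_-$ is close, and it does not change. Then $F_K=\log d(K_-,K)+O(C_P/d)$ both before and after the jump.

The area formula therefore gives
$$\int\operatorname{Var}_{[t_1,t_2]}F_K\,d\phi\le C_PS\,|t_2-t_1| ,$$
so $\dot\Psi$ is Lipschitz. With (3) and Proposition 3 we obtain our first result.

**Theorem 1.** *In every smooth one-parameter family of billiards on the square torus with disjoint scatterers of positive curvature, $\lambda$ is continuously differentiable and its derivative is locally Lipschitz. No condition on the horizon is needed.*

The same holds for the exponent of the flow. By Abramov's formula it is $\lambda$ divided by the mean free path, which is smooth in $t$.

Continuity of $\lambda$ in the table goes back to Chernov [5]; see also his survey [7]. The perturbation theories of Chernov and Dolgopyat [8] and of Demers and Zhang [9] give log-Lipschitz and Hölder moduli for statistical quantities. We know of no earlier bound on a second derivative of $\lambda$. For smooth hyperbolic flows the entropy depends smoothly on parameters [10], but Section 2.3 shows that Theorem 1 cannot be improved to $C^2$.

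# 2 The Sinai Billiard

Now take disks of radius $R<1/2$ centred on $\mathbb Z^2$. This is the unfolded Sinai billiard of [1], and $\lambda(R)$ is the exponent of its disk-to-disk map. From here on a prime denotes $d/dR$. Since $|\nu|=4\pi R$ and the mean of $\log\cos\alpha$ is $\log2-1$, formula (3) becomes
$$\lambda(R)=1-\log R+\frac{\Psi(R)}{4\pi R}+\mathcal E(R),\qquad\mathcal E=\frac1{|\nu|}\sum_{n\ge1}E_n.\tag{17}$$

The remainder $\mathcal E$ is scale invariant. For small $R_0$, rescale lengths so that $P=1/R_0$ and the radius is $t=R/R_0\in[1,2]$. Then $C_0$ is an absolute constant and $\eta\le C/P$. As $d\ge P$, Lemma 1(a) gives $S\le CP^{-2}\log P$.

The first bound in (9) now yields $\sum n^2\Omega_n\le CP^{-2}\log P$. By (4) and (14), $\sum|E_n|$ obeys the same bound. Interpolating for the first derivative and undoing the scaling, we get
$$\mathcal E^{(k)}(R)=O\big(R^{2-k}\log(1/R)\big),\qquad k=0,1,2,\tag{18}$$
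where the case $k=2$ holds almost everywhere.

## 2.1 The Farey sum

The function $\Psi''$ can be computed exactly. We use the Farey description of free paths, as in [2, 3, 11].

Let $\mathcal F$ be the set of pairs $(b,a)$ of lattice vectors with $\det(b,a)=1$ and $a\cdot b\ge0$. Fix a direction $\theta$ that is not a lattice direction, and let $w_\parallel,w_\perp$ be the components of $w$ along it and to its left.

The pairs whose cone contains $\theta$ form the Farey chain. It starts with two coordinate vectors. The pair $(b,a)$ is followed by $(b,a+b)$ if $a_\perp>-b_\perp$, and by $(a+b,a)$ otherwise. Along the chain, $\max(a_\perp,-b_\perp)$ decreases to zero.

Stop at the first pair for which this maximum is less than $2R$. This pair has $a_\perp-b_\perp\ge2R$. For the initial pair this holds because $2R<1$. For a later pair, $a_\perp-b_\perp$ is the previous maximum.

The line $x_\perp=R$ is tangent to the disk at $0$. It cuts the disks with $0<w_\perp<2R$, in the order of $w_\parallel$. Let $w=ka+lb$ be such a centre with $w_\parallel>0$. If $k\le0$, then $w_\perp>0$ forces $l<0$ and hence $w_\parallel<0$. If $k\ge1$ and $l<0$, then $w_\perp\ge a_\perp-b_\perp\ge2R$. Thus $k\ge1$ and $l\ge0$, so the first disk ahead is $a$. Likewise the first disk behind is $-b$. Formula (16) becomes
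$$\Psi'=2\int_0^{2\pi}\log\frac{|a||b|}{|a+b|}\,d\theta .$$

The step $(b,a)\to(b,a+b)$ changes the integrand by
$$\Delta(b,a)=\log\frac{|a+b|^2}{|a|\,|a+2b|}.$$
It is taken when $\theta$ lies between $b$ and $a+b$ and $a_\perp\ge2R$. On this range $a_\perp=|a|\sin(\arg a-\theta)$ decreases from $1/|b|$ to $1/|a+b|$.

Put $Q=1/(2R)$. The measure of the directions that take the step has $R$-derivative $-2(|a|^2-4R^2)^{-1/2}$ if $|b|<Q<|a+b|$, and zero otherwise. By reflection symmetry, the steps of the other kind contribute equally. Hence, whenever $Q$ is not the length of a primitive vector,
$$\Psi''(R)=-8\sum_{\substack{(b,a)\in\mathcal F\\ |b|<Q<|a+b|}}\frac{\Delta(b,a)}{\sqrt{|a|^2-4R^2}}.\tag{19}$$
Termwise differentiation is legitimate. Locally in $R$ only finitely many $b$ occur, and for fixed $b$ the terms are $O(|a|^{-3})$.

To regroup (19), write its condition as $\mathbf 1_{|b|<Q}-\mathbf 1_{|a+b|<Q}$ and use complex notation. Let $v$ be primitive with $|v|^2=N$. The solutions of $\det(v,a)=1$ are $a=v(z+k)$, $k\in\mathbb Z$, where
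$$z=\frac{j+\mathrm i}{N},\qquad j\in\mathcal Z_N=\{0\le j<N:\ j^2+1\equiv0 \bmod N\}.$$
Classically, the map $v\mapsto j$ is four-to-one onto $\mathcal Z_N$.

The pairs with $b=v$ are those with $k\ge0$. For $N\ge2$, the only pair with $a+b=v$ is $a=vz$, $b=v(1-z)$. It has the same denominator in (19) as the term $k=0$. Therefore
$$\Psi''(R)=-32\sum_{N<Q^2}\ \sum_{j\in\mathcal Z_N}T(N,j,R),\tag{20}$$
where, for $N\ge2$,
$$T=\frac{\log\big(|z+1|^2|2-z|/|z+2|\big)}{\sqrt{N|z|^2-4R^2}}+\sum_{k\ge1}\frac{\log\big(|z+k+1|^2/(|z+k|\,|z+k+2|)\big)}{\sqrt{N|z+k|^2-4R^2}} .$$
The term $N=1$ is smooth and bounded for $R\le1/4$.

Put $x=j/N$. Since $j^2\ge N-1$, we have $|z+k|=(x+k)(1+O(1/N))$ and $1/x=O(\sqrt N)$. Replacing $z$ by $x$ changes the $k$-th logarithm by $O(N^{-2}(k+1)^{-2})$. Also $4R^2\le1/N$ and $N|z|^2\ge1$. It follows that
$$T=N^{-1/2}\big(\Phi(x)+O(1/N)\big),\tag{21}$$
where
$$\Phi(x)=\frac1x\log\frac{(1+x)^2(2-x)}{2+x}-\sum_{k\ge1}\frac1{x+k}\log\Big(1-\frac1{(x+k+1)^2}\Big).$$

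The function $\Phi$ is smooth on $[0,1]$. Its first term is positive, because $(1+x)^2(2-x)-(2+x)=x(2-x^2)$. The term $k=1$ then shows that
$$\Phi\ge\tfrac12\log\tfrac98 .\tag{22}$$

## 2.2 The small scatterer limit

We first compute the mean of $\Phi$. Put $L(y)=-\log(1-(1+y)^{-2})$. Then
$$\Phi(x)=\sum_{k\ge0}\frac{L(x+k)}{x+k}+\frac{\log\big(x(2-x)\big)}{x}.$$
Integrate over $(\epsilon,1)$, substitute $x=y/(1+y)$ in the last term, and let $\epsilon\to0$. The mismatch of the lower limits costs $O(\epsilon\log\epsilon)$, and we get
$$\int_0^1\Phi\,dx=\int_0^\infty L(y)\Big(\frac1y-\frac1{y(1+y)}\Big)dy=-\int_1^\infty\log(1-w^{-2})\frac{dw}w=\frac{\pi^2}{12}.$$

The ratio $j/N$ is the offset whose uniform distribution is argued heuristically in the appendix of [2]. We use a weak form of Hooley's theorem [12]: for integers $l\ne0$,
$$\sum_{N\le X}\sum_{j\in\mathcal Z_N}e^{2\pi\mathrm i\,lj/N}=O_\varepsilon\big(|l|X^{3/4+\varepsilon}\big).$$
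For $l=0$, counting primitive lattice points gives $3X/(2\pi)+O(X^{1/2}\log X)$.

The symmetry $j\mapsto N-j$ lets us replace $\Phi(x)$ by $\frac12(\Phi(x)+\Phi(1-x))$, whose Fourier coefficients are $O(l^{-2})$. Use Hooley's bound for $0<|l|\le X$ and the trivial bound beyond. This gives
$$\sum_{N\le X}\sum_{j\in\mathcal Z_N}\Phi(j/N)=\frac\pi8X+O(X^{3/4+\varepsilon}).$$
The errors in (21) have a bounded sum. Partial summation in (20) therefore yields
$$\Psi''(R)=-\frac{4\pi}R+O(R^{-1/2-\varepsilon}).\tag{23}$$

In particular $\Psi'=O(\log(1/R))$. The mean free path is at most $1/(2R)$, so Jensen's inequality gives $0\le\Psi\le CR\log(1/R)$. Hence $R\Psi'-\Psi\to0$, and $R\Psi'-\Psi=\int_0^Rs\Psi''(s)\,ds$. By (17) and (18),
$$\lambda'=-\frac1R+\frac1{4\pi R^2}\int_0^Rs\Psi''(s)\,ds+O\big(R\log(1/R)\big),$$
$$\lambda''=\frac1{R^2}+\frac{\Psi''(R)}{4\pi R}-\frac1{2\pi R^3}\int_0^Rs\Psi''(s)\,ds+O\big(\log(1/R)\big).\tag{24}$$
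Together with (19), this determines $\lambda''$ up to a logarithmic error. Inserting (23) gives the following.

**Theorem 2.** *For every $\varepsilon>0$, as $R\to0$,*
$$\lambda'(R)=-\frac2R+O(R^{-1/2-\varepsilon}),\qquad \lambda''(R)=\frac2{R^2}+O(R^{-3/2-\varepsilon}),$$
*the second formula holding almost everywhere. In particular, $\lambda$ is strictly decreasing and strictly convex on some interval $(0,R_*)$.*

One integration gives
$$\lambda=-2\log R+C_*+O(R^{1/2-\varepsilon}).$$
Dahlqvist [1, 2] derived this limit law with $C_*=1-4\log2+27\zeta(3)/(2\pi^2)$. Boca and Zaharescu [3] proved the existence of the limit, with error $o(1)$. They print a different constant for the entropy, but their limit for the mean of $\log\tau$, inserted in (17), gives Dahlqvist's value. Neither work controls a derivative of $\lambda$. Our integrated error term does not reach the $O(R\log^2R)$ conjectured in [2].

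## 2.3 Opening corridors

The corridor along a primitive vector $v$ has width $1/|v|-2R$ [13]. If $|v|^2=N$, it opens as $R$ decreases through
$$R_N=\frac1{2\sqrt N}.$$
At that radius the terms with index $N$ enter (20), while all other terms are continuous. So $\Psi'$ has one-sided derivatives at $R_N$, and by (21)
$$\frac{\Psi''(R_N+)-\Psi''(R_N-)}{4\pi R_N}=\frac{16}\pi\sum_{j\in\mathcal Z_N}\Phi(j/N)+O(1).$$

By (17), $\lambda'$ is the sum of $\Psi'/(4\pi R)$, a $C^1$ function, and $\mathcal E'$. By (18), the Lipschitz constant of $\mathcal E'$ near $R_N$ is $O(\log N)$. Hence, for large $N$ and all sufficiently small $s>0$,
$$\frac{\lambda'(R_N+s)-2\lambda'(R_N)+\lambda'(R_N-s)}{s}=\frac{16}\pi\sum_{j\in\mathcal Z_N}\Phi(j/N)+O(\log N).\tag{25}$$

If $\lambda'$ were differentiable at $R_N$, the left side would tend to zero with $s$. By (22), this is impossible once $|\mathcal Z_N|$ exceeds a sufficiently large multiple of $\log N$.

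Such $N$ exist. If $N$ is the product of the first $k$ primes congruent to $1$ modulo $4$, then $|\mathcal Z_N|=2^k$, whereas $\log N=O(k\log k)$. Along this sequence the right side of (25) tends to infinity.

**Theorem 3.** *There is an absolute constant $A$ such that $\lambda$ is not twice differentiable at $R_N$ whenever $N\ge A$ and $j^2+1\equiv0\pmod N$ has at least $A\log N$ roots. There are infinitely many such radii. Thus $\lambda$ is locally $C^{1,1}$ on $(0,1/2)$, but it is not $C^2$ on any interval $(0,R_*)$.*

The exponent of the flow is $2R\lambda/(1-\pi R^2)$, so it fails to be twice differentiable at the same radii. We expect a jump of $\lambda''$ at every sufficiently small corridor radius, but the error term in (25) is too large to prove this when the congruence has few roots.
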